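\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\\}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Vorticity alignment without a Type I assumption]{Vorticity alignment for Navier-Stokes with no-slip boundary conditions and without a Type I assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
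\maketitle

\noindent{\bf Abstract} We consider the three-dimensional Navier-Stokes equations in a smooth domain with no-slip boundary condition. We prove that an interior or boundary point is regular if, near this point and at almost every time, the vorticity lies in a double cone wherever it is large. The cone may be arbitrarily wide, its axis may depend on time in any way, and no Type I bound is assumed. In particular, any modulus of continuity for the direction of the vorticity prevents blow-up. This extends the Constantin-Fefferman criterion to no-slip boundaries and, in the whole space, removes the restriction to H\"older exponents of at least $\frac12$. The proof rests on a new a priori estimate, uniform in time, in the region where the vorticity is of moderate size.

\section{Introduction}

Let $\Omega\subset\R^3$ be a domain with smooth boundary, the case $\Omega=\R^3$ being allowed. We study the unforced Navier-Stokes equations with no-slip boundary condition
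\begin{equation}\label{e.ns}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0,\qquad u|_{\partial\Omega}=0.
\end{equation}
We write $\omega=\nabla\times u$ for the vorticity and $\xi=\omega/|\omega|$ for its direction.

Constantin and Fefferman \cite{CF} proved that a solution in $\R^3$ stays smooth as long as
\begin{equation}\label{e.align}
|\xi(x,t)\times\xi(y,t)|\leq\eta(|x-y|)\qquad\text{whenever}\quad|\omega(x,t)|,\,|\omega(y,t)|>M,
\end{equation}
with $\eta(s)=cs$. Beir\~ao da Veiga and Berselli \cite{BB} reached $\eta(s)=cs^{1/2}$. Both proofs use the enstrophy balance. Under the no-slip condition this balance contains a boundary integral which one does not know how to control \cite{BdV07}. The criteria for no-slip boundaries in \cite{GHM,GGH,BP} avoid this difficulty by assuming the Type I bound
\begin{equation}\label{e.typeI}
|u(x,t)|\leq\frac{M_0}{\sqrt{T-t}}.
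\end{equation}
Two questions remained.
\begin{itemize}
\item[\textbf{(Q1)}] Does \eqref{e.align} with $\eta(s)=cs$ prevent blow-up under the no-slip condition? For the half-space this is question (Q) of Barker and Prange \cite{BP}; see also \cite{BdV07}.
\item[\textbf{(Q2)}] Can the exponent $\frac12$ be lowered without a Type I bound, even in $\R^3$? See \cite{BdV16}.
\end{itemize}
The answer to both is yes. In fact the direction need not be continuous at all. Our main theorem is local. In it, $\Omega(x,r)=\Omega\cap B(x,r)$ and $Q(x,t,r)=\Omega(x,r)\times(t-r^2,t)$. Suitable weak solutions and regular points are defined in subsection \ref{sec.notation}.

\begin{theorem}\label{thm.main}
Let $x_0\in\overline\Omega$ and let $(u,p)$ be a suitable weak solution of \eqref{e.ns} in $Q(x_0,T,R_0)$. Let $\kappa\in(0,1]$ and $M>0$. Suppose that for almost every $t\in(T-R_0^2,T)$ there is a unit vector $e(t)$ such that
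\begin{equation}\label{e.cone}\tag{DC}
|\xi(x,t)\cdot e(t)|\geq\kappa\qquad\text{for almost every }x\in\Omega(x_0,R_0)\text{ with }|\omega(x,t)|>M.
\end{equation}
Then $(x_0,T)$ is a regular point of $u$.
\end{theorem}

We call \eqref{e.cone} the double cone condition. Nothing is required of the map $t\mapsto e(t)$.

\begin{corollary}\label{cor.global}
Let $\Omega$ be $\R^3$, $\R^3_+$ or a bounded smooth domain. Let $u$ be the strong solution of \eqref{e.ns} on $[0,T)$, $T<\infty$, with divergence-free initial data $u_0\in H^1_0(\Omega)$. Suppose that there are $\kappa,\rho,M>0$ such that, for all $t\in(0,T)$,
\[
|\xi(x,t)\cdot\xi(y,t)|\geq\kappa\qquad\text{whenever}\quad|x-y|<\rho\quad\text{and}\quad|\omega(x,t)|,\,|\omega(y,t)|>M.
\]
Then $u$ extends as a strong solution beyond $T$. In particular, this is the case if \eqref{e.align} holds for some function $\eta$ with $\eta(s)\to0$ as $s\to0$.
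\end{corollary}

\begin{remark}
Suppose that $(x_0,T)$ is singular. By Theorem \ref{thm.main} there are times $t_n\uparrow T$ with the following property: the directions $\xi(x,t_n)$, for $|x-x_0|<1/n$ and $|\omega(x,t_n)|>n$, come within distance $1/n$ of every great circle. So there are intense vorticity vectors, at the same time and at nearby points, which are almost orthogonal.
\end{remark}

\subsection{Earlier work and strategy of the proof}

Under \eqref{e.typeI}, Giga and Miura \cite{GM} showed that any modulus of continuity suffices in $\R^3$. This was extended to the half-space with no-slip condition by Giga, Hsu and Maekawa \cite{GHM}, and to bounded domains by Giga, Gu and Hsu \cite{GGH}. Barker and Prange \cite{BP} proved local versions near a flat boundary, and showed that alignment is only needed on sets shrinking to the singular point. In these works the Type I bound provides a blow-up limit, and alignment makes this limit two-dimensional.

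The closest work without a Type I bound is that of Lei, Ren and Tian \cite{LRT}. They prove Theorem \ref{thm.main} when $x_0$ is an interior point and the axis $e$ does not depend on time. Their Corollary 1.6 allows the axis to move, but only if the angle condition holds wherever $\omega\neq0$, and they point out that they cannot restrict it to the region of large vorticity. Their results therefore do not cover \eqref{e.align}, even in $\R^3$.

We take from \cite{LRT} the idea of flipping the vorticity. If \eqref{e.cone} holds with $M=0$, then $\operatorname{sgn}(\omega\cdot e)\,\omega$ is divergence-free and points into a single cone. Its flux through a small ball is then bounded by its flux through a large regular shell, and this is a scale-invariant bound on $\omega$. When $M>0$, flux leaks through the set $\{|\omega|\leq M\}$. In \cite{LRT} the leak is handled through the evolution equation of $\omega\cdot e$. This requires a fixed axis, and at a no-slip wall it would meet the vorticity created there.

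Our proof has two new ingredients. First, we bound the leak a priori, at each time separately (Theorem \ref{thm.apriori} below). The axis is then free to move, and no evolution equation is used at the wall. This yields bounds on the scaled energies.

Second, we need to break the scale invariance. The De Giorgi-Nash-Moser argument used for this in \cite{LRT} is also tied to a fixed axis. We observe instead that the flux bound makes $|\omega(x,T)|/|x-x_0|$ integrable on a wedge around a plane through $x_0$. A related obstruction to profiles $|\omega|\sim|x|^{-2}$ with coherent direction is noted by Gruji\'c \cite{Gr}. The vorticity of a blow-up limit thus vanishes on an open set at the final time. By the unique continuation theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, it vanishes on the whole regular set at that time. Hence the flux is small near $(x_0,T)$, and regularity follows.

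\subsection{An a priori estimate where the vorticity is moderate}

The next result involves no geometric hypothesis.

\begin{theorem}\label{thm.apriori}
Let $x_0\in\overline\Omega$, let $(u,p)$ be a suitable weak solution of \eqref{e.ns} in $Q(x_0,T,R_0)$, and let $M>0$. There are $R_1,K>0$ such that, for almost every $t\in(T-R_1^2,T)$ and all $R\leq R_1$,
\begin{equation}\label{e.apriori}
\int_{\Omega(x_0,R)\cap\{|\omega(\cdot,t)|\leq M\}}|\omega\cdot\nabla\omega|(x,t)\,dx\leq KR^{1/10}.
\end{equation}
\end{theorem}

Away from the boundary, we in fact bound an average of the areas of level sets of the components of $\omega$. Bounds of this kind, averaged in time, go back to Constantin \cite{Co}. The point of \eqref{e.apriori} is that it is uniform in time. The reason is that the estimate is subcritical. A ball of radius $r$ in which $u$ is regular at scale $r$ contributes almost $r^2$, while only $O(r^{-9/5})$ balls of that radius are needed at any given time. Near the wall, $\omega$ may be unbounded even where $u$ is bounded \cite{Kang}. There we use that the normal component and the tangential derivatives of $\omega$ are better behaved.

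\subsection{Alignment on concentrating sets}

Theorem \ref{thm.main} requires \eqref{e.cone} in a fixed neighbourhood of $x_0$ and at almost all times. We do not know whether, without a Type I bound, these sets can be replaced by shrinking balls or by a sequence of times. Under \eqref{e.typeI}, both replacements are possible for the alignment condition.

\begin{theorem}\label{thm.slices}
Let $u$ be a mild solution of \eqref{e.ns} in $\R^3_+\times(0,T)$, with divergence-free initial data in $C_0^\infty(\R^3_+)$, which satisfies \eqref{e.typeI}. Let $x_0\in\overline{\R^3_+}$, $\delta>0$, $M>0$, $t_n\uparrow T$ and $\eta_n\to0$. Suppose that
\[
|\xi(x,t_n)\times\xi(y,t_n)|\leq\eta_n
\]
for all $x,y\in\R^3_+\cap B(x_0,\delta\sqrt{T-t_n})$ with $|\omega(x,t_n)|,\,|\omega(y,t_n)|>M$. Then $(x_0,T)$ is a regular point.
\end{theorem}

This contains both assertions of \cite[Theorem 1]{BP}. There $\delta$ depends on $M_0$ and $u_0$, and alignment is required at all times close to $T$. Our proof follows theirs, with spatial analyticity as the additional input.

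\subsection{Outline}

Section \ref{sec.local} collects local estimates up to the boundary. Theorem \ref{thm.apriori} is proved in Section \ref{sec.apriori}. In Section \ref{sec.flux} we bound the flux and the scale-critical quantities under \eqref{e.cone}. Theorem \ref{thm.main} and Corollary \ref{cor.global} are proved in Section \ref{sec.main}, and Theorem \ref{thm.slices} in Section \ref{sec.slices}.

\subsection{Notation and definitions}\label{sec.notation}

We write $B(r)=B(0,r)$ and $d(x)=\dist(x,\partial\Omega)$. The space $L_{s,l}$ is $L^l$ in time with values in $L^s$ in space. The space $W^{2,1}_{s,l}$ consists of the $v$ with $v,\nabla v,\nabla^2v,\partial_tv\in L_{s,l}$.

\begin{definition}
The pair $(u,p)$ is a \emph{suitable weak solution} in $Q=Q(x_0,T,R_0)$ if the following hold. We have $u\in L_{2,\infty}(Q)$, $\nabla u\in L^2(Q)$ and $p\in L^{3/2}(Q)$. The equations hold in the sense of distributions, and $u$ has zero trace on $\partial\Omega\cap B(x_0,R_0)$. For all nonnegative $\varphi\in C_0^\infty(B(x_0,R_0)\times(T-R_0^2,\infty))$ and almost every $t<T$,
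\[
\int_\Omega\varphi|u|^2(x,t)\,dx+2\int^t\!\!\int_\Omega\varphi|\nabla u|^2\leq\int^t\!\!\int_\Omega|u|^2(\partial_t\varphi+\Delta\varphi)+(|u|^2+2p)\,u\cdot\nabla\varphi.
\]
A point $(x,t)$ with $x\in\overline\Omega$ is \emph{regular} if $u\in L^\infty(Q(x,t,r))$ for some $r>0$, and \emph{singular} otherwise.
\end{definition}

We use the representative of $u$ that is weakly continuous in time. We may subtract any $L^{3/2}$ function of time from $p$. For a cylinder $Q=Q(x,t,r)$ we set
\begin{gather*}
A=\frac1r\sup_{t-r^2<s<t}\int_{\Omega(x,r)}|u|^2,\qquad E=\frac1r\int_Q|\nabla u|^2,\qquad D=\frac1{r^2}\int_Q|p-(p)_{\Omega(x,r)}|^{3/2},\\
C=\frac1{r^2}\int_Q|u|^3,\qquad H=\frac1r\int_Q|u|^4,\qquad N=r^{-7/12}\|u\|_{L_{12/5,6}(Q)},
\end{gather*}
where $(p)_{\Omega(x,r)}$ is the spatial mean. We write $A(r)$, $E(r)$, and so on, when the centre is understood. These quantities are invariant under the scaling $(u,p)\mapsto(ru,r^2p)(x+r\,\cdot,t+r^2\,\cdot)$. To work \emph{at unit scale} means to apply this scaling. Then $\Omega_\theta$ and $Q_\theta$ denote the concentric sets of radius $\theta$, and $d$ is the distance to the rescaled boundary.

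Theorems \ref{thm.main} and \ref{thm.apriori} are local. To prove them, we move $(x_0,T)$ to $(0,0)$, replace $\Omega$ by a bounded smooth domain which agrees with it near $0$, and zoom in. We may thus assume that $(u,p)$ is suitable in $Q(0,0,4)$ and that $M\leq1$. We may also assume that either $B(5)\subset\Omega$, or $0\in\partial\Omega$ and $\partial\Omega\cap B(5)$ is a graph so flat that $d$ is smooth in $\overline\Omega\cap B(4)$.

All cylinders are contained in $Q(0,0,4)$ and centred at points of $\overline\Omega$. Each $\Omega(x,r)$ is then star-shaped with respect to a ball of radius $r/8$. So the Sobolev, Poincar\'e and Gagliardo-Nirenberg inequalities hold at unit scale with uniform constants. The letter $c$ denotes constants that depend only on $\Omega$ and on exponents. The letter $K$ denotes constants that may also depend on the solution, $\kappa$ and $M$.

\section{Local estimates up to the boundary}\label{sec.local}

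We use the following known results. The references treat cylinders which are interior or centred on the boundary, and the general case follows by covering.

\smallskip\noindent\textbf{(K1) Local Stokes estimate} (\cite{Ser09,VS}; see also \cite{SS}). Let $1<m\leq s<\infty$. At unit scale, let $v,\nabla v,q\in L_{m,3/2}(Q_1)$ and $f\in L_{s,3/2}(Q_1)$. Suppose that $\partial_tv-\Delta v+\nabla q=f$ and $\nabla\cdot v=0$ in $Q_1$, and that $v=0$ on $\partial\Omega$. Then
\[
\|v\|_{W^{2,1}_{s,3/2}(Q_{1/2})}+\|\nabla q\|_{L_{s,3/2}(Q_{1/2})}\leq c\big(\|f\|_{L_{s,3/2}(Q_1)}+\big\||v|+|\nabla v|+|q|\big\|_{L_{m,3/2}(Q_1)}\big).
\]

\smallskip\noindent\textbf{(K2) Partial regularity} (\cite{CKN,LS} in the interior, \cite{Ser02,SSS} at the boundary; see also \cite[Appendix A]{AB}). There is $\ep_*\in(0,1)$ such that $C+D\leq\ep_*$ on $Q(x,t,r)$ implies $|u|\leq c/r$ in $Q(x,t,r/2)$. Moreover, the set of $x$ such that $(x,0)$ is singular has one-dimensional Hausdorff measure $\mathcal H^1$ equal to zero.

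\smallskip\noindent\textbf{(K3) Interior regularity} (\cite{Serrin}). If $B(x,r)\subset\Omega$ and $|u|\leq L/r$ in $Q(x,t,r)$, then $|\nabla^ju|\leq c(j,L)r^{-1-j}$ in $Q(x,t,r/2)$ for every $j$. By the vorticity equation, $\omega$ and its spatial derivatives are then Lipschitz in time, with the corresponding bounds.

\smallskip
We call a cylinder \emph{good} if $C+D\leq\ep_*$ on it. We also use the usual consequence of the local energy inequality,
\begin{equation}\label{e.energy}
A(r/2)+E(r/2)\leq c\big(C^{2/3}+C+C^{1/3}D^{2/3}\big)(r).
\end{equation}

\subsection{The vorticity in a good cylinder}

\begin{lemma}\label{lem.good}
Consider a good cylinder at unit scale and let $h=\min(d,1)$. In $Q_{1/128}$, up to and including the final time, we have
\begin{gather}
|\nabla^ju|\leq c_jh^{-1-j}\qquad(j\geq0),\label{e.interior}\\
|\omega|\leq ch^{-2/5},\qquad|\omega\cdot\nabla d|\leq ch^{3/5},\qquad|\omega\cdot\nabla\omega|\leq ch^{-4/5}.\label{e.wall}
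\end{gather}
\end{lemma}

\begin{proof}
By (K2) and \eqref{e.energy}, $|u|\leq c$ in $Q_{1/2}$ and $E(1/2)\leq c$. Applying (K3) in balls of radius $h/4$ gives \eqref{e.interior} in $Q_{1/8}$. This implies \eqref{e.wall} where $h\geq1/128$. It remains to consider points with $h=d<1/128$.

\step{Step 1: H\"older continuity of tangential derivatives}
We apply (K1) three times, with $f=-u\cdot\nabla u$, $m=3/2$ and $s=2,6,72$ in turn. This is possible because $u$ is bounded, $W^{2,2}\subset W^{1,6}$ and $W^{2,6}\subset W^{1,\infty}$. We obtain
\begin{equation}\label{e.W21}
\|u\|_{W^{2,1}_{72,3/2}(Q_{1/16})}+\|\nabla p\|_{L_{72,3/2}(Q_{1/16})}\leq c.
\end{equation}
Let $n=\nabla d$ and $X_i=e_i\times n$ for $i=1,2,3$, where $(e_i)$ is the canonical basis. These fields are smooth, divergence-free and tangent to $\partial\Omega$. Set
\[
v_i=X_i\cdot\nabla u-u\cdot\nabla X_i,\qquad q_i=X_i\cdot\nabla p.
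\]
Then $\nabla\cdot v_i=0$ and $v_i=0$ on $\partial\Omega$. Applying the operator $w\mapsto X_i\cdot\nabla w-w\cdot\nabla X_i$ to the equation gives $\partial_tv_i-\Delta v_i+\nabla q_i=f_i$ in $Q_{1/16}$, where
\[
|f_i|\leq c\big(|\nabla^2u|+|\nabla u|^2+|\nabla p|+1\big).
\]
By the inequality $\|\nabla u\|_{L^{144}}^2\leq c\|u\|_{L^\infty}\|u\|_{W^{2,72}}$ and \eqref{e.W21}, the functions $f_i,v_i,\nabla v_i,q_i$ are bounded in $L_{72,3/2}(Q_{1/16})$. So (K1) bounds $v_i$ in $W^{2,1}_{72,3/2}(Q_{1/32})$. This space embeds in $L^\infty_tC^{5/8}_x$, since $2-\frac3{72}-\frac43=\frac58$.

\step{Step 2: interpolation}
Fix $(x,t)\in Q_{1/128}$ with $h=d(x)<1/128$. Let $w$ be $u(\cdot,t)$ or $v_i(\cdot,t)$, and let $\|\cdot\|$ be the supremum norm on $B(x,h/2)$. Since $w$ vanishes on $\partial\Omega$, Step 1 gives $\|w\|\leq ch^{5/8}$. By \eqref{e.interior}, $h^k\|\nabla^kw\|\leq c_kh^{-2}$. Taking $k=210$, we find for $j\leq2$
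\[
h^j|\nabla^jw(x)|\leq c\|w\|^{1-j/k}\big(\|w\|+h^k\|\nabla^kw\|\big)^{j/k}\leq ch^{3/5}.
\]
Hence
\[
|X_i\cdot\nabla u|\leq ch^{3/5},\qquad|\omega|+|X_i\cdot\nabla\omega|\leq ch^{-2/5},\qquad|\nabla\omega|\leq ch^{-7/5}.
\]
Now \eqref{e.wall} follows from the identities
\[
\omega\cdot n=\sum_iX_i\cdot\nabla u_i,\qquad\omega\cdot\nabla\omega=(\omega\cdot n)\,n\cdot\nabla\omega+\sum_i(\omega\cdot X_i)\,X_i\cdot\nabla\omega.\qedhere
\]
\end{proof}

\subsection{Decay of the pressure}

The next estimate uses the splitting of the pressure introduced by Seregin \cite{Ser02}.

\begin{lemma}\label{lem.pressure}
For $0<\theta\leq\frac12$,
\[
D(\theta r)\leq c\theta\big(D+E^{3/4}+C^{1/2}\big)(r)+c\theta^{-2}\big(N^{3/2}E^{3/4}\big)(r).
\]
\end{lemma}

\begin{proof}
We work at unit scale and write $\|\cdot\|$ for the norm of $L_{12/11,3/2}(Q_1)$. By H\"older's inequality, $\|u\cdot\nabla u\|\leq NE^{1/2}$. Let $(u^1,p^1)$ solve the Stokes system in the whole rescaled domain, on the time interval $(-1,0)$, with zero initial and boundary data and force $-\mathbf 1_{Q_1}u\cdot\nabla u$. Maximal regularity \cite{GS} gives
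\[
\|\partial_tu^1\|+\|\nabla^2u^1\|+\|\nabla p^1\|\leq cNE^{1/2}.
\]
This inequality is scale-invariant, so $c$ does not depend on $r$. Integration in time and interpolation bound $\|u^1\|+\|\nabla u^1\|$ by $cNE^{1/2}$. The Poincar\'e-Sobolev inequality gives the same bound for $\|p^1-(p^1)_{\Omega_1}\|_{L^{3/2}(Q_1)}$.

The pair $(u-u^1,p^2)$, with $p^2=p-p^1$, solves the Stokes system without force in $Q_1$. By (K1) with $m=12/11$ and $s=3$,
\[
\|\nabla p^2\|_{L_{3,3/2}(Q_{1/2})}\leq c\big(C^{1/3}+E^{1/2}+D^{2/3}+NE^{1/2}\big).
\]
By the Poincar\'e and H\"older inequalities, $p^2$ contributes at most $c\theta\|\nabla p^2\|^{3/2}_{L_{3,3/2}(Q_{1/2})}$ to $D(\theta)$. The contribution of $p^1$ is at most $c\theta^{-2}(NE^{1/2})^{3/2}$.
\end{proof}

\begin{lemma}\label{lem.small}
\textup{(i)} For every $L$ there are $\ep(L),\theta(L)>0$ with the following property. If $A+E+D\leq L$ and $C\leq\ep(L)$ on $Q(x,t,r)$, then $Q(x,t,\theta(L)r)$ is good.

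\textup{(ii)} If $(x,t)$ is regular, then $Q(x,t,r)$ is good for all small $r$.
\end{lemma}

\begin{proof}
(i) H\"older's inequality gives $N\leq A^{1/4}C^{1/6}$. We may assume $L\geq1\geq\ep$. By Lemma \ref{lem.pressure},
\[
(C+D)(\theta r)\leq\theta^{-2}\ep+c\theta L+c\theta^{-2}L^{9/8}\ep^{1/4}.
\]
Choose $\theta$ first and then $\ep$.

(ii) Since $u$ is bounded near $(x,t)$, we have $C(r)=O(r^3)$. By (K1), $\nabla p\in L_{2,3/2}$ near $(x,t)$, so that $D(r)=O(r^{1/4})$.
\end{proof}

\section{Proof of the a priori estimate}\label{sec.apriori}

We need an elementary lemma, in the spirit of Yomdin's quantitative Sard theory \cite{Yo}.

\begin{lemma}\label{lem.sublevel}
Let $k\geq2$ and let $f$ be a real $C^k$ function on a ball $B\subset\R^3$ of radius $z$, with $|\nabla^kf|\leq Lz^{-k}$. For $0<\mu\leq L$,
\[
\int_{B\cap\{|f|\leq\mu\}}|\nabla f|\,dx\leq c_kz^2L^{1/k}\mu^{1-1/k}.
\]
\end{lemma}

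\begin{proof}
We may take $z=1$. Let $\ell=(\mu/L)^{1/k}$. Cut a chord of $B$, parallel to a coordinate axis, into at most $3/\ell$ intervals $I$ of length at most $\ell$. On $I$, a Taylor polynomial $P$ of degree $k-1$ satisfies $|f-P|\leq\mu$ and $|f'-P'|\leq\mu/\ell$. Since $P$ has at most $k$ intervals of monotonicity,
\[
\int_{I\cap\{|f|\leq\mu\}}|f'|\leq\int_{I\cap\{|P|\leq2\mu\}}|P'|+\mu\leq(4k+1)\mu.
\]
Sum over the intervals, integrate over the chords, and sum over the three axes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.apriori}]
With the normalisation of subsection \ref{sec.notation}, we prove the theorem with $R_1=1$.

\step{Step 1: the contribution of one good cylinder}
We claim that if $Q(x,t,r)$ is good and $r\leq1$, then
\begin{equation}\label{e.oneball}
\int_{\Omega(x,r/256)\cap\{|\omega(\cdot,t)|\leq M\}}|\omega\cdot\nabla\omega|(y,t)\,dy\leq cr^{19/10}.
\end{equation}
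At unit scale the threshold becomes $\mu=Mr^2\leq1$. By \eqref{e.wall}, the region $\{h\leq\mu^{10}\}$ contributes at most $c\mu^2$ to the rescaled integral.

Let $z\in[\mu^{10},1]$ be dyadic. The layer $\Omega_{1/256}\cap\{z/2<h\leq z\}$ is covered by at most $cz^{-2}$ balls of radius $z/512$ centred in it. On each of them $|\nabla^k\omega|\leq c_kz^{-2-k}$, by \eqref{e.interior}. We apply Lemma \ref{lem.sublevel} to each component of $\omega$, with $L=c_kz^{-2}$. Since $|\omega\cdot\nabla\omega|\leq\mu|\nabla\omega|$ on the domain of integration, the layer contributes at most
\[
c_k\,\mu\cdot z^{-2}\cdot z^2z^{-2/k}\mu^{1-1/k}=c_kz^{-2/k}\mu^{2-1/k}.
\]
The sum over $z$ is at most $c_k\mu^{2-21/k}$. With $k=420$, the rescaled integral is therefore at most $c\mu^{39/20}$. Undoing the scaling multiplies it by $r^{-2}$, and \eqref{e.oneball} follows.

\step{Step 2: counting the cylinders that are not good}
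The energy bounds give $u\in L_{18/5,3}$ and $u\cdot\nabla u\in L_{9/8,3/2}$. By (K1), $\nabla p\in L_{9/8,3/2}(Q(0,0,2))$. After subtracting a function of time, $p\in L_{9/5,3/2}(Q(0,0,2))$. Hence
\[
g(s)=\|u(\cdot,s)\|^3_{L^{18/5}(\Omega(0,2))}+\|p(\cdot,s)\|^{3/2}_{L^{9/5}(\Omega(0,2))}
\]
belongs to $L^1(-4,0)$. For measurable $S\subset\Omega(0,2)$, H\"older's inequality gives
\begin{equation}\label{e.holder}
\int_S\big(|u|^3+|p|^{3/2}\big)(x,s)\,dx\leq|S|^{1/6}g(s).
\end{equation}
Let $\mathcal T$ be the set of $t\in(-1,0)$ such that $\sup_{r\leq1}r^{-2}\int_{t-r^2}^tg<\infty$. It has full measure. For $t\in\mathcal T$, \eqref{e.holder} shows that $C+D=O(r^{1/2})$ on $Q(x,t,r)$, uniformly in $x\in\overline{\Omega(0,1)}$. So at these times all sufficiently small cylinders are good.

Now let $r\leq\frac12$ and $t\in(-1,0)$. Let $x_1,\dots,x_J\in\Omega(0,1)$ be $r/256$-separated points such that no $Q(x_i,t,2r)$ is good. The balls $B(x_i,2r)$ have bounded overlap. Applying \eqref{e.holder} to their union gives $J\ep_*\leq cr^{-2}(Jr^3)^{1/6}\|g\|_{L^1}$. Thus
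\begin{equation}\label{e.count}
J\leq Kr^{-9/5},
\end{equation}
with $K$ independent of $t$.

\step{Step 3: summation}
Fix $t\in\mathcal T$ and $R\leq1$, and put $r_j=2^{-j}R$. Let $S_j$ be the set of $x\in\Omega(0,R)$ for which $j$ is the least integer $i\geq0$ such that $Q(x,t,r_i)$ is good. The sets $S_j$ cover $\Omega(0,R)$. Choose a maximal $r_j/256$-separated subset of $S_j$. The balls of radius $r_j/256$ around its points cover $S_j$. There are at most $c$ of them if $j=0$, and at most $Kr_j^{-9/5}$ if $j\geq1$, by \eqref{e.count}. By \eqref{e.oneball}, the left-hand side of \eqref{e.apriori} is at most
\[
cR^{19/10}+K\sum_{j\geq1}r_j^{19/10-9/5}\leq KR^{1/10}.\qedhere
\]
\end{proof}

\section{Vorticity flux and scale-critical quantities}\label{sec.flux}

In this section and the next we assume the hypotheses of Theorem \ref{thm.main}. We remove from $\mathcal T$ the null set of times at which \eqref{e.cone} fails.

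\subsection{The flux estimate}

For a unit vector $e$, we define the open wedge
\[
W(e)=\{x\in\R^3:\ |x\cdot e|<\kappa|x|/2\}.
\]

\begin{proposition}\label{prop.flux}
Let $t\in\mathcal T$, $0<R\leq1$ and $\zeta\in C_0^\infty(B(R))$ with $0\leq\zeta\leq1$. Then, at time $t$,
\begin{equation}\label{e.flux}
\sup_{y\in\R^3,\,\sigma>0}\frac1\sigma\int_{\Omega(y,\sigma)}\zeta|\omega|\,dx+\int_{\Omega\cap W(e(t))}\frac{\zeta|\omega|}{|x|}\,dx\leq K\Big(\int_\Omega|\omega||\nabla\zeta|\,dx+R^{1/10}\Big).
\end{equation}
The constant $K$ does not depend on $t$, $R$ or $\zeta$.
\end{proposition}

\begin{proof}
\leavevmode

\step{Step 1: the flipped vorticity}
Since $t\in\mathcal T$, the field $\omega=\omega(\cdot,t)$ is smooth in $\Omega(0,1)$. It satisfies \eqref{e.wall} there, with constants depending on $t$. Let $e=e(t)$ and $\gamma(s)=\max(-1,\min(1,s))$. Following \cite{LRT}, we flip the vorticity and set
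\[
V=\gamma\Big(\frac{\omega\cdot e}{\kappa M}\Big)\,\omega.
\]
On the open set $\{|\omega|>M\}$ we have $|\omega\cdot e|\geq\kappa|\omega|>\kappa M$, so the scalar factor is locally constant and equal to $\pm1$. Since $\nabla\cdot\omega=0$, it follows that
\begin{equation}\label{e.V}
|V|\leq|\omega|,\qquad V\cdot e\geq\kappa(|\omega|-M),\qquad|\nabla\cdot V|\leq\frac{|\omega\cdot\nabla\omega|}{\kappa M}\mathbf 1_{\{|\omega|\leq M\}}.
\end{equation}

Let $\phi$ be Lipschitz with $|\phi|\leq1$. We test $\nabla\cdot V$ against $\zeta\phi\chi_\lambda$, where $\chi_\lambda=\min(1,(d/\lambda-1)_+)$. By \eqref{e.wall}, the term containing $\nabla\chi_\lambda$ is at most
\[
\frac1\lambda\int_{\Omega(0,1)\cap\{\lambda<d<2\lambda\}}|\omega\cdot\nabla d|\,dx=O(\lambda^{3/5}).
\]
Letting $\lambda\to0$ and using \eqref{e.V} and Theorem \ref{thm.apriori}, we obtain
\begin{equation}\label{e.test}
\int_\Omega\zeta\,V\cdot\nabla\phi\,dx\leq\int_\Omega|\omega||\nabla\zeta|\,dx+KR^{1/10}.
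\end{equation}

\step{Step 2: the test function}
For $y\in\R^3$ and $b>0$, let
\[
\varrho(x)=\big(|x-y|^2+b^2\big)^{1/2},\qquad\phi(x)=\gamma\Big(\frac{2(x-y)\cdot e}{\kappa\varrho(x)}\Big),\qquad W_b=\{|(x-y)\cdot e|<\kappa\varrho/2\}.
\]
Outside $W_b$, $\nabla\phi=0$ almost everywhere. In $W_b$, \eqref{e.V} gives
\[
V\cdot\nabla\phi=\frac2{\kappa\varrho}\Big(V\cdot e-\frac{(x-y)\cdot e}{\varrho}\,\frac{V\cdot(x-y)}{\varrho}\Big)\geq\frac{|\omega|-2M}{\varrho}.
\]
Since $\int_{B(R)}\varrho^{-1}\leq cR^2$, \eqref{e.test} bounds $\int_{\Omega\cap W_b}\zeta|\omega|/\varrho$ by the right-hand side of \eqref{e.flux}.

For $b=2\sigma/\kappa$, the ball $B(y,\sigma)$ lies in $W_b$ and $\varrho\leq3\sigma/\kappa$ on it. This bounds the first term of \eqref{e.flux}. For the second term, take $y=0$, note that $W(e)\subset W_b$, and let $b\to0$.
\end{proof}

\subsection{From the flux to the velocity}

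\begin{lemma}\label{lem.velocity}
Let $\zeta\in C_0^\infty(B(1))$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ on $B(a)$. Let $\tau,\Lambda>0$, and suppose that for almost every $t\in(-\tau,0)$,
\begin{equation}\label{e.morrey}
\int_{\Omega(y,\sigma)}\zeta|\omega(x,t)|\,dx\leq\Lambda\sigma\qquad\text{for all }y\in\R^3,\ \sigma>0.
\end{equation}
Then there is $r_1>0$ such that, on all cylinders $Q(x,0,r)$ with $|x|<a/2$ and $r\leq r_1$,
\[
H(r)\leq c\Lambda^2\big(E(2r)+\Lambda^2\big),\qquad N(r)^{12}\leq c\Lambda^{10}\big(E(2r)+\Lambda^2\big).
\]
The constant $c$ does not depend on $\zeta$, $a$, $\tau$ or $\Lambda$.
\end{lemma}

\begin{proof}
Extend $u$ by zero outside $\Omega$. By the no-slip condition, the extension is divergence-free and its curl is the zero extension of $\omega$. The field $\zeta u$ has curl $\zeta\omega+\nabla\zeta\times u$ and divergence $\nabla\zeta\cdot u$. The representation formula in $\R^3$ therefore gives, for almost every $z\in B(3a/4)$,
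\[
|u(z,t)|\leq c\int\frac{\zeta(y)|\omega(y,t)|}{|z-y|^2}\,dy+K_\zeta,
\]
where $K_\zeta$ depends only on $\zeta$, $a$ and $\|u\|_{L_{2,\infty}}$. Choose $r_1\leq a/8$ with $r_1^2\leq\tau$ and $r_1K_\zeta\leq\Lambda$.

We pass to unit scale and use Hedberg's argument \cite{He}. Let $\mathcal M$ be the Hardy-Littlewood maximal function of $|\omega|\mathbf 1_{\Omega_2}$. Split the integral at $|z-y|=\lambda\in(0,1]$ and use \eqref{e.morrey} on dyadic annuli. This gives $|u|\leq c(\lambda\mathcal M+\Lambda/\lambda)$ in $\Omega_1$. Optimising in $\lambda$, we find $|u|^2\leq c\Lambda(\mathcal M+\Lambda)$. By the maximal theorem,
\[
\|u\|^2_{L^4(\Omega_1)}\leq c\Lambda\big(\|\omega\|_{L^2(\Omega_2)}+\Lambda\big),\qquad\|u\|^2_{L^{12/5}(\Omega_1)}\leq c\Lambda\big(\|\omega\|_{L^{6/5}(\Omega_2)}+\Lambda\big).
\]
By \eqref{e.morrey} and interpolation, $\|\omega\|_{L^{6/5}(\Omega_2)}\leq(2\Lambda)^{2/3}\|\omega\|_{L^2(\Omega_2)}^{1/3}$. Raise the two inequalities to the powers $2$ and $6$ respectively, and integrate in time.
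\end{proof}

\subsection{Boundedness of the scaled energy and pressure}

\begin{proposition}\label{prop.typeI}
There are $\Lambda_0,\tau_0,r_0,L>0$ such that
\begin{equation}\label{e.wedge}
\int_{\Omega(0,1/2)\cap W(e(t))}\frac{|\omega(x,t)|}{|x|}\,dx\leq\Lambda_0\qquad\text{for all }t\in\mathcal T\cap(-\tau_0,0),
\end{equation}
and
\begin{equation}\label{e.scaled}
A+E+D+H\leq L\qquad\text{on all }Q(x,0,r)\text{ with }|x|<\tfrac14,\ r\leq r_0.
\end{equation}
\end{proposition}

\begin{proof}
\leavevmode

\step{Step 1: a regular shell}
We localise in a regular shell, as in \cite{NP,LRT}. By (K2), there is $a\in(\frac12,1)$ such that $(x,0)$ is regular for all $x\in\overline\Omega$ with $|x|=a$. By Lemma \ref{lem.small}(ii), Lemma \ref{lem.good} and compactness, $|\omega|\leq K\min(d,1)^{-2/5}$ in a thin shell around this sphere, for $t\in(-\tau_0,0)$ and some $\tau_0>0$.

Choose $\zeta\in C_0^\infty(B(1))$ with $0\leq\zeta\leq1$, $\zeta=1$ on $B(1/2)$ and $\nabla\zeta$ supported in this shell. The right-hand side of \eqref{e.flux} is then bounded by some $\Lambda_0$, uniformly in $t\in\mathcal T\cap(-\tau_0,0)$. This gives \eqref{e.wedge}, and also \eqref{e.morrey} with $\Lambda=\Lambda_0$.

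\step{Step 2: iteration}
Fix $x\in\overline\Omega\cap B(1/4)$ and let $Y(r)=1+E(r)+D(r)$, with centre $(x,0)$. By Lemma \ref{lem.velocity} and the inequality $C\leq cH^{3/4}$, we have for $r\leq r_1$
\[
C(r/2)\leq KY(r)^{3/4},\qquad N(r/2)\leq KY(r)^{1/12}.
\]
Also $(E+D)(r/2)\leq cY(r)$. For $\theta\leq\frac14$, the inequality \eqref{e.energy} and Lemma \ref{lem.pressure}, both applied at radius $r/2$, give
\[
E(\theta r)\leq K\theta^{-1}Y(r)^{11/12},\qquad D(\theta r)\leq K\theta Y(r)+K\theta^{-2}Y(r)^{7/8}.
\]
Fix $\theta$ with $K\theta\leq\frac14$. Young's inequality yields $Y(\theta r)\leq\frac12Y(r)+K$, with a new $K$. Since $Y(r_1)$ is bounded uniformly in $x$, so is $\sup_{r\leq r_1}Y(r)$. The bounds on $H$ and $A$ follow from Lemma \ref{lem.velocity} and \eqref{e.energy}.
\end{proof}

\section{The geometric regularity criterion}\label{sec.main}

We use the following form of \cite[Theorem 4.1]{ESS}.

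\smallskip\noindent\textbf{(K4) Unique continuation.} Let $w\in W^{2,1}_{2,2}(B(y,\rho)\times(-\tau,0))$ be vector-valued. Suppose that $|\partial_sw-\Delta w|\leq c_0(|w|+|\nabla w|)$, and that $|w(z,s)|\leq c_k(|z-y|+|s|^{1/2})^k$ for every $k$. Then $w(\cdot,0)=0$ in $B(y,\rho)$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
\leavevmode

\step{Step 1: zooming in}
Let $r_k\downarrow0$ and $\Omega^{(k)}=r_k^{-1}\Omega$. Define $u^{(k)}(y,s)=r_ku(r_ky,r_k^2s)$, extended by zero, and $\omega^{(k)}=\nabla\times u^{(k)}$. The domains converge to $\Omega^{(\infty)}$, which is $\R^3$ or a half-space whose boundary contains $0$.

By \eqref{e.scaled} with $x=0$, the sequence $u^{(k)}$ is bounded in $L_{2,\infty}\cap L^2_tH^1_x$, hence in $L^{10/3}$, on each set $B(\rho)\times(-\rho^2,0)$. The rescaled pressures are bounded in $L^{3/2}$ there, after subtracting their means. We apply the Aubin-Lions lemma on compact subsets of $\Omega^{(\infty)}$ and use the $L^{10/3}$ bound near the boundary. Along a subsequence,
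\begin{equation}\label{e.strong}
u^{(k)}\to U\quad\text{in }L^3(B(\rho)\times(-\rho^2,0))\quad\text{for every }\rho>0.
\end{equation}
The bound on $H$ shows that $U$ belongs to $L^4$ on these sets.

\step{Step 2: a set of uniform regularity}
Since $U\in L^4$ locally, the usual covering argument shows that
\[
\frac1\rho\int_{-\rho^2}^0\int_{B(y,\rho)}|U|^4\to0\qquad\text{as }\rho\to0
\]
for $\mathcal H^1$-almost every $y$. Let $y\in\overline{\Omega^{(\infty)}}$ be such a point, and choose $y_k\in\overline{\Omega^{(k)}}$ with $y_k\to y$. By H\"older's inequality and \eqref{e.strong}, there is $\rho>0$ such that $C\leq\ep(L)$ on $Q(r_ky_k,0,r_k\rho)$ for all large $k$. By \eqref{e.scaled} and Lemma \ref{lem.small}(i), the cylinders $Q(r_ky_k,0,\theta(L)r_k\rho)$ are good for all large $k$.

Let $G$ be the union of all the balls $B(y,\theta(L)\rho/256)$ obtained in this way and of the complement of $\overline{\Omega^{(\infty)}}$. Then $G$ is open and $\mathcal H^1(\R^3\setminus G)=0$. In particular $G'=G\cap\Omega^{(\infty)}$ is connected, being the complement of a relatively closed $\mathcal H^1$-null set in a convex open set.

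Let $h_k=\min(1,\dist(\cdot,\partial\Omega^{(k)}))$. By Lemma \ref{lem.good}, for each compact $S\subset G$ there is $\tau_S>0$ such that, for large $k$,
\begin{equation}\label{e.uniform}
|\omega^{(k)}|\leq K_Sh_k^{-2/5},\qquad|\nabla^ju^{(k)}|\leq K_{S,j}h_k^{-1-j}\qquad\text{in }(S\cap\Omega^{(k)})\times(-\tau_S,0].
\end{equation}
If $S\subset G'$, the vorticity equation makes $\omega^{(k)}$ uniformly Lipschitz in time. Hence $\omega^{(k)}$ converges uniformly on $S\times(-\tau_S,0]$ to $\omega^{(\infty)}=\nabla\times U$. Near each point of $G'\times\{0\}$, all spatial derivatives of $U$ are bounded and
\begin{equation}\label{e.vorticity}
\partial_s\omega^{(\infty)}-\Delta\omega^{(\infty)}=\omega^{(\infty)}\cdot\nabla U-U\cdot\nabla\omega^{(\infty)}.
\end{equation}

\step{Step 3: the final vorticity vanishes on a wedge}
Choose $t_j\in\mathcal T$ with $t_j\uparrow0$ and such that $e(t_j)$ converges to some $e$. Almost every $x\in\Omega(0,1/2)$ is regular at time $0$, and at such points $\omega(x,t_j)\to\omega(x,0)$. By \eqref{e.wedge} and Fatou's lemma, $|\omega(x,0)|/|x|$ is integrable on $\Omega(0,1/2)\cap W(e)$. This integral is scale-invariant. So for compact $S\subset G'\cap W(e)\cap B(\rho)$ and large $k$,
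\[
\int_S\frac{|\omega^{(k)}(y,0)|}{|y|}\,dy\leq\int_{\Omega(0,\rho r_k)\cap W(e)}\frac{|\omega(x,0)|}{|x|}\,dx\longrightarrow0.
\]
Thus $\omega^{(\infty)}(\cdot,0)=0$ on $G'\cap W(e)$. This open set is not empty, because $W(e)$ is open and symmetric under $y\mapsto-y$.

\step{Step 4: unique continuation}
Let $Z$ be the set of points of $G'$ near which $\omega^{(\infty)}(\cdot,0)$ vanishes. It is open and not empty. Let $y_*\in G'\cap\overline Z$, and choose $\rho$ with $\overline{B(y_*,3\rho)}\subset G'$. Take $y\in Z\cap B(y_*,\rho)$ and a ball $B\subset B(y_*,\rho)$ around $y$ on which $\omega^{(\infty)}(\cdot,0)=0$. Differentiating \eqref{e.vorticity} in space and integrating in time, we get for small $|s|$ and every $j$
\[
\|\omega^{(\infty)}(\cdot,s)\|_{C^j(B)}\leq K_j\int_s^0\|\omega^{(\infty)}(\cdot,s')\|_{C^{j+2}(B)}\,ds'.
\]
By iteration, $|\omega^{(\infty)}|\leq K_m|s|^m$ on $B$ for every $m$. So (K4) applies in $B(y,2\rho)$, and $y_*\in Z$. Since $G'$ is connected,
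\begin{equation}\label{e.vanish}
\omega^{(\infty)}(\cdot,0)=0\qquad\text{in }G'.
\end{equation}

\step{Step 5: smallness of the flux and conclusion}
Since $\mathcal H^1(\R^3\setminus G)=0$, some sphere $\{|y|=a\}$ with $1<a<2$ lies in $G$. Choose $\psi\in C_0^\infty(B(2))$ with $0\leq\psi\leq1$, $\psi=1$ on $B(1)$ and $S=\supp\nabla\psi\subset G$. We claim that
\begin{equation}\label{e.smallflux}
\lim_{\tau\to0}\,\limsup_{k\to\infty}\,\sup_{-\tau<s<0}\int|\omega^{(k)}(y,s)||\nabla\psi(y)|\,dy=0.
\end{equation}
Indeed, let $\lambda\in(0,1)$. By \eqref{e.uniform}, the region $\{h_k<\lambda\}$ contributes $O(\lambda^{3/5})$, uniformly in $k$ and $s$. For large $k$, the rest of $S\cap\Omega^{(k)}$ lies in a fixed compact subset of $G'$. There the uniform convergence of $\omega^{(k)}$, the continuity of $\omega^{(\infty)}$ and \eqref{e.vanish} show that the contribution tends to zero. Letting $\lambda\to0$ proves \eqref{e.smallflux}.

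Let $\Lambda>0$ be arbitrary. We apply Proposition \ref{prop.flux} with $\zeta=\psi(\cdot/r_k)$ and $R=2r_k$. The integral $\int|\omega||\nabla\zeta|$ at time $r_k^2s$ equals the integral in \eqref{e.smallflux}. So we can fix $\tau$ and $k$ such that \eqref{e.morrey} holds, with this $\Lambda$, for all $t\in\mathcal T\cap(-\tau r_k^2,0)$. By Lemma \ref{lem.velocity} and \eqref{e.scaled}, on $Q(0,0,r)$ with $r$ small,
\[
C(r)\leq cH(r)^{3/4}\leq c\big(\Lambda^2(L+\Lambda^2)\big)^{3/4}.
\]
For small $\Lambda$ the right-hand side is at most $\ep(L)$. By Lemma \ref{lem.small}(i) and (K2), the point $(0,0)$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.global}]
The solution is smooth for $0<t<T$ and satisfies the energy equality. Hence $u\in L^3(\Omega\times(0,T))$ and $u\cdot\nabla u\in L_{9/8,3/2}(\Omega\times(0,T))$. By maximal regularity \cite{GS}, $\nabla p\in L_{9/8,3/2}+L_{2,2}$, where the second part comes from $u_0$. So $(u,p)$ is a suitable weak solution near each point $(x_0,T)$ with $x_0\in\overline\Omega$.

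Fix $x_0$ and $t$. If $|\omega(y,t)|>M$ for some $y\in\Omega(x_0,\rho/2)$, let $e(t)=\xi(y,t)$. Otherwise let $e(t)$ be arbitrary. Then \eqref{e.cone} holds in $\Omega(x_0,\rho/2)$, and $(x_0,T)$ is regular by Theorem \ref{thm.main}.

If $\Omega$ is $\R^3$ or $\R^3_+$, the global integrability of $u$ and $\nabla p$ shows that $Q(x,T,\sqrt T)$ is good for all large $|x|$, and the constants in (K2) do not depend on $x$. By compactness, in all cases $u\in L^\infty(\Omega\times(T-\tau,T))$ for some $\tau>0$. The Ladyzhenskaya-Prodi-Serrin criterion then extends $u$ beyond $T$.
\end{proof}

\section{Alignment on concentrating time slices}\label{sec.slices}

\begin{proof}[Proof of Theorem \ref{thm.slices}]
We move $(x_0,T)$ to $(0,0)$ and set $r_k=\sqrt{-t_k}$.

\step{Step 1: the blow-up limit}
The bound \eqref{e.typeI} implies $A+E+D\leq L$ on $Q(0,0,r)$ for some $L$ and all small $r$. This is \cite[Theorem 2]{BP} at a boundary point and \cite{SZ} at an interior point. As in Step 1 of Section \ref{sec.main}, a subsequence of the rescaled solutions satisfies \eqref{e.strong}. The limit $U$ obeys $|U|\leq M_0/\sqrt{-s}$, and $A,E\leq L$ on all cylinders centred at $(0,0)$. By (K3), $\omega^{(k)}\to\omega^{(\infty)}$ locally uniformly in $\Omega^{(\infty)}\times(-\infty,0)$.

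If $\Omega^{(\infty)}$ is a half-space, then $U$ is a mild solution, smooth up to the boundary for $s<0$ \cite[Section 4]{BP}. If $\Omega^{(\infty)}=\R^3$, then $U$ satisfies the Duhamel formula up to an additive function of time \cite[Lemma 3.1]{KNSS}.

\step{Step 2: the limit is two-dimensional}
At a point where $\omega^{(\infty)}(y,-1)\neq0$, we have $|\omega(r_ky,t_k)|>M$ for large $k$. The hypothesis thus gives a unit vector $e$ with $\omega^{(\infty)}(\cdot,-1)\times e=0$ in $\Omega^{(\infty)}\cap B(\delta)$. Bounded solutions are analytic in space in the interior \cite{Ka}, so this identity holds in all of $\Omega^{(\infty)}$.

The zero extension $U_1$ of $U(\cdot,-1)$ is bounded and divergence-free in $\R^3$, and its curl is parallel to $e$. Being divergence-free, this curl is invariant under translations along $e$. Hence $U_1(\cdot+\lambda e)-U_1$ is bounded and harmonic, and so is a constant. This constant is additive and bounded in $\lambda$, so it vanishes. If $\Omega^{(\infty)}$ is a half-space and $e$ is not tangent to its boundary, it follows that $U_1=0$, and we replace $e$ by a tangent vector.

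In all cases, translations along $e$ preserve $\Omega^{(\infty)}$ and $U(\cdot,-1)$. By uniqueness of bounded mild solutions (see \cite{BJ} for the half-space), they preserve $U(\cdot,s)$ for $-1<s<0$. In $\R^3$ the additive function of time is harmless, since it cancels in $U(\cdot+\lambda e,s)-U(\cdot,s)$.

\step{Step 3: conclusion}
Letting the radius tend to infinity in the bounds on $A$ and $E$, we find on the plane $e^\perp$ that
\[
\sup_{-1<s<0}\|U\|^2_{L^2(e^\perp)}+\int_{-1}^0\|\nabla U\|^2_{L^2(e^\perp)}\,ds\leq2L.
\]
By Ladyzhenskaya's inequality, $U\in L^4(e^\perp\times(-1,0))$. Therefore
\[
\frac1\rho\int_{-\rho^2}^0\int_{B(\rho)}|U|^4\leq2\int_{-\rho^2}^0\|U\|^4_{L^4(e^\perp)}\,ds\to0\qquad\text{as }\rho\to0.
\]
By \eqref{e.strong}, $C\leq\ep(L)$ on $Q(0,0,\rho r_k)$ for some small $\rho$ and large $k$. Lemma \ref{lem.small}(i) and (K2) show that $(0,0)$ is regular.
\end{proof}

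\end{document}
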